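\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Thm}[Prop]{Theorem}

\theoremstyle{remark}
\newtheorem{Ex}[Prop]{Example}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bG}{{\bf G}}
\newcommand{\tG}{\widetilde{\bf G}}
\newcommand{\bT}{{\bf T}}
\newcommand{\bH}{{\bf H}}
\newcommand{\bM}{{\bf M}}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Lengths in Zariski dense subsemigroups]{Lengths in Zariski dense subsemigroups and isospectral locally symmetric spaces}
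\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The set of translation lengths of a Zariski dense subsemigroup of an arithmetic lattice determines the symmetric space and, outside types $A_n$ ($n\geq2$), $D_{2n+1}$ and $E_6$, the commensurability class of the lattice. In particular, outside these types, isospectral compact irreducible locally symmetric spaces of higher rank are commensurable. For absolutely simple groups, this consequence was known under Schanuel's conjecture. Our proof is unconditional.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{intro}

Let $\bG$ be a nontrivial connected semisimple $\Q$-group of adjoint type, none of whose $\Q$-simple factors is anisotropic over $\R$. We write $G$ for the group of real points of the product of the isotropic $\R$-simple factors of $\bG$, and $X$ for the symmetric space of $G$. We equip $X$ with any $G$-invariant Riemannian metric, so that there is one free scaling constant for each irreducible factor. Let $\fa$ be the Lie algebra of a maximal $\R$-split torus, $\fa^+\subset\fa$ be a Weyl chamber and $\lambda:G\rightarrow\fa^+$ be the Jordan projection. The metric induces a Euclidean norm on $\fa$.

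An isometry $\gamma$ of $X$ is axial if it translates some geodesic by a distance $\ell(\gamma)>0$. When $\gamma$ is in $G$, one has $\ell(\gamma)=\|\lambda(\gamma)\|$. For $\Gamma\subset\Isom(X)$, we let $L(\Gamma)$ be the set of the numbers $\ell(\gamma)$, where $\gamma\in\Gamma$ is axial. If $\Gamma$ is a torsion free discrete group, this is the set of lengths of the closed geodesics of $\Gamma\backslash X$, with no marking and no multiplicities.

An arithmetic lattice is a subgroup $\Lambda\subset\Isom(X)$ which is commensurable with the image of $\bG(\Z)$. We call a subsemigroup $\Gamma\subset\Lambda$ Zariski dense if $\Gamma\cap G$ is Zariski dense in $G$. Two lattices, acting on spaces $X_1$ and $X_2$, are commensurable if they share a subgroup of finite index once $X_1$ and $X_2$ are identified by a suitable isometry.

Linear relations between the Jordan projections of a Zariski dense subsemigroup $\Gamma$ are well understood. By a theorem of Prasad \cite{P}, $\Gamma$ contains loxodromic elements, that is, elements whose Jordan projection is interior to $\fa^+$. Benoist \cite{Be2} showed that the Jordan projections generate a dense subgroup of $\fa$ (see \cite{OS} for another proof). Guivarc'h and Raugi \cite{GR}, and then Grama, Quint and Xiao \cite{GQX}, obtained stronger forms of this non-arithmeticity which involve the complex eigenvalues. Prasad and Rapinchuk \cite{PR1} constructed elements whose eigenvalues are as multiplicatively independent as possible. In rank at least two, however, an equality of lengths is a \emph{quadratic} relation between logarithms of algebraic numbers, and very little is known about such relations.

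This is the obstacle in the problem of deciding whether isospectral arithmetic manifolds are commensurable. They need not be isometric \cite{V}. Commensurability was proved by Reid \cite{R} for surfaces and by Chinburg, Hamilton, Long and Reid \cite{CHLR} in dimension three. When $G$ is absolutely simple, Prasad and Rapinchuk \cite{PR2} proved it outside types $A_n$ ($n\geq 2$), $D_{2n+1}$ and $E_6$, the type $D_{2n}$ being settled in \cite{PR3,Ga}. In rank at least two, their theorem assumes Schanuel's conjecture. Bhagwat, Pisolkar and Rajan \cite{BPR} avoided the conjecture by assuming, instead of isospectrality, that the representations of $G$ on the spaces $L^2(\Lambda_i\backslash G)$ are equivalent. Here we remove the conjecture without strengthening isospectrality, and we treat all semisimple groups and all invariant metrics.

Say that a subset of $(0,\infty)$ is negligible if, for every $\varepsilon>0$, it has $O(e^{\varepsilon t})$ elements in $(0,t]$. Our main result is

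\begin{Thm}\label{main}
For $i=1,2$, let $\bG_i$ and $X_i$ be as above, $\Lambda_i\subset\Isom(X_i)$ be an arithmetic lattice and $\Gamma_i\subset\Lambda_i$ be a Zariski dense subsemigroup. Assume that $L(\Gamma_1)=L(\Gamma_2)$ or, more generally, that the sets $L(\Gamma_1)\setminus L(\Lambda_2)$ and $L(\Gamma_2)\setminus L(\Lambda_1)$ are negligible.
\begin{itemize}
\item[(i)] The spaces $X_1$ and $X_2$ are isometric.
\item[(ii)] The group $\bG_2$ is an inner form of $\bG_1$, with the same Tits index over $\Q$ and over every completion of $\Q$. Given $X_1$ and $\Lambda_1$, there are finitely many possibilities for the commensurability class of $\Lambda_2$.
\item[(iii)] If $\bG_1$ has no absolutely simple factor of type $A_n$ or $D_{2n+1}$ with $n\geq 2$, or of type $E_6$, then $\Lambda_1$ and $\Lambda_2$ are commensurable. More generally, this holds as soon as, for every prime $p$, the semisimple anisotropic kernel of $\bG_1$ over $\Q_p$ has no factor of type other than $A_1$.
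\end{itemize}
\end{Thm}

A locally symmetric manifold is called irreducible if none of its finite covers is a nontrivial Riemannian product.

\begin{Cor}\label{isospectral}
Let $M_1$ and $M_2$ be compact locally symmetric manifolds of noncompact type whose Laplace operators on functions have the same spectrum. Assume that both are arithmetic, or that both are irreducible and $M_1$ has rank at least two. Then both are arithmetic and the conclusions of Theorem \ref{main} hold. In particular, $M_1$ and $M_2$ are locally isometric and, outside types $A_n$, $D_{2n+1}$ ($n\geq2$) and $E_6$, they have a common finite Riemannian cover.
\end{Cor}

\begin{Ex}
Let $\bG_1={\rm PGL}_d$ with $d\geq3$. Up to scaling, the length of an axial element of ${\rm SL}_d(\Z)$ with eigenvalues $z_1,\ldots,z_d$ is the square root of $\sum_j(\log|z_j|)^2$. As $\bG_1$ is split, the last part of the theorem applies: an arithmetic lattice with the same set of lengths as a finite index subgroup of ${\rm PGL}_d(\Z)$ is commensurable with it. Some restriction in (iii) is necessary, since Lubotzky, Samuels and Vishne \cite{LSV} built isospectral noncommensurable compact quotients of the same symmetric space out of division algebras.

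In type $A_1$, we obtain that isospectral compact arithmetic quotients of products of hyperbolic planes and hyperbolic $3$-spaces are always commensurable.
\end{Ex}

We prove nothing about an individual quadratic relation between logarithms. The point is that the hypothesis provides exponentially many relations of controlled height. The counting method of Pila and Wilkie \cite{PW} and the functional analogue of Schanuel's conjecture, due to Ax \cite{Ax}, then force most of them to come from linear relations. This combination of tools follows the strategy of Pila and Zannier \cite{PZ}; we are not aware of an earlier application to length spectra. The control of heights is essential. In particular, we do not treat the weaker hypothesis $\Q L(\Lambda_1)=\Q L(\Lambda_2)$, which is also studied in \cite{PR2}. Under that hypothesis, (i) fails for suitably scaled spaces of types $B_n$ and $C_n$ (see \cite{GaR}).

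\section{Arithmetic lattices and maximal tori}
\label{sectori}

As in \cite{PR2}, we will compare $\bG_1$ and $\bG_2$ through their maximal tori. In this section we set up the notation and state the comparison that we need.

\subsection{Heights}
Let $\Qb\subset\mathbb C$ be the field of algebraic numbers, $\mathcal G$ be its Galois group over $\Q$ and $c\in\mathcal G$ be complex conjugation. The quotient $\mathbb E$ of $\Qb^\times$ by the group of roots of unity is a $\Q$-vector space, which we write additively, and $\mathcal G$ acts on it. For a $\mathcal G$-module $E$, we let $E^c$ be the space of fixed points of $c$. The map $z\mapsto\log|z|$ defines a linear map $\Log:\mathbb E\rightarrow\R$. It is injective on $\mathbb E^c$, since this space consists of the classes of positive real numbers.

We denote by $h$ the absolute logarithmic Weil height (see \cite[Chap.~1]{BG}). It defines a norm on the $\Q$-vector space $\mathbb E$. For $D,t\geq1$, we let $\mathcal L(D,t)$ be the set of real numbers $x$ such that $e^x$ is algebraic, of degree at most $D$ and height at most $t$.

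\begin{Lem}\label{northcott}
Fix $D,n\geq1$. For $t\geq1$, there are $O(e^{D(D+1)t})$ algebraic numbers of degree at most $D$ and height at most $t$. For any subspace $E\subset\mathbb E$ of dimension at most $n$, only $O(t^n)$ of them have their class in $E$. The constants depend only on $D$ and $n$.
\end{Lem}

\begin{proof}
The coefficients of the minimal polynomial over $\Z$ of such a number are at most $2^De^{Dt}$ in absolute value. This gives the first bound. The quotient of two such numbers has degree at most $D^2$. By the first bound, it is either one of $O(1)$ roots of unity, or has height at least some $\eta=\eta(D)>0$. The height extends to a seminorm on $E\otimes_\Q\R$, and an $\eta$-separated subset of a ball of radius $t$ has at most $(1+2t/\eta)^n$ elements.
\end{proof}

\subsection{Eigenvalues}
\label{eigenvalues}
Let $\Lambda\subset\Isom(X)$ be an arithmetic lattice. The group $\Isom(X)$ acts faithfully on the Lie algebra of $G$ and contains $G$ as a normal subgroup of some finite index $m$. The projection $\bG(\Q)\rightarrow G$ is injective. Since $\bG$ is adjoint, its image is the commensurator in $G$ of the image of $\bG(\Z)$, by \cite[Theorems 2 and 3]{Bo}. We may therefore regard $\Lambda^\flat=\Lambda\cap G$ as a subgroup of $\bG(\Q)$, commensurable with $\bG(\Z)$. For $\gamma$ in $\Lambda$, we set $\lambda(\gamma)=\frac1m\lambda(\gamma^m)$. The formula $\ell(\gamma)=\|\lambda(\gamma)\|$ then holds for every axial element of $\Lambda$. Axial elements of $\Lambda^\flat$ are semisimple.

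We use the simple restricted roots as coordinates on $\fa\simeq\R^r$. For $\gamma$ in $\Lambda^\flat$, we let $E(\gamma)\subset\mathbb E$ be the span of the eigenvalues of $\Ad\gamma$ on the Lie algebra of $\bG$. This is a $\mathcal G$-submodule.

\begin{Lem}\label{heights}
There exist $C,D\geq1$ with the following properties. If $\gamma\in\Lambda^\flat$ is axial, the eigenvalues of $\Ad\gamma$ have degree at most $D$ and height at most $C\ell(\gamma)$, and the coordinates of $\lambda(\gamma)$ belong to $\Log E(\gamma)^c$. If $\gamma\in\Lambda$ is axial and $t\geq\max(1,\ell(\gamma))$, the coordinates of $\lambda(\gamma)$ belong to $\mathcal L(D,Ct)$.
\end{Lem}

\begin{proof}
Let $\gamma\in\Lambda^\flat$ be axial. The characteristic polynomial of $\Ad\gamma$ has rational coefficients, and its roots are algebraic integers because a power of $\gamma$ is in $\bG(\Z)$. Their heights are thus bounded by the logarithm of the spectral radius of $\Ad\gamma$, which is $O(\|\lambda(\gamma)\|)$. Every coordinate of $\lambda(\gamma)$ is equal to $\frac12\log(z\overline z)$ for one of these roots $z$. This proves the assertions for $\Lambda^\flat$. For $\gamma$ in $\Lambda$, apply them to $\gamma^m$ and increase $D$.
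\end{proof}

\subsection{Maximal tori}
For a maximal $\Q$-torus $\bT$ of $\bG$, let $V(\bT)$ be the tensor product with $\Q$ of its character group, $P(\bT)\subset V(\bT)$ be the weight lattice and $W(\bT)$ be the Weyl group. The lattice dual to $P(\bT)$ is the coroot lattice $Q^\vee(\bT)\subset V(\bT)^*$. For $\gamma$ in $\Lambda^\flat\cap\bT(\Q)$, evaluating characters at $\gamma$ gives a surjective morphism of $\mathcal G$-modules
$$e_\gamma:V(\bT)\rightarrow E(\gamma).$$

The space of fixed points of $c$ in $V(\bT)^*\otimes\R$ is the Lie algebra $\fa_\bT$ of the largest $\R$-split subtorus of $\bT$. It contains $\Log\circ e_\gamma$, which is the logarithm of the hyperbolic part of $\gamma$. Given a place $v$ of $\Q$, we say that $\bT$ is maximally split at $v$ if it contains a maximal $\Q_v$-split torus of $\bG$. If $\bT$ is maximally split at $\infty$, some element of $G$ conjugates $\fa_\bT$ to $\fa$ and $\Log\circ e_\gamma$ to $\lambda(\gamma)$. This identification preserves the rational structures, and it equips $\fa_\bT$ with a norm which does not depend on choices.

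The main step towards Theorem \ref{main} is the following statement, which is established in Section \ref{seclengths}.

\begin{Prop}\label{commontorus}
Under the assumptions of Theorem \ref{main}, let $\Sigma$ be a finite set of primes. There exist maximal $\Q$-tori $\bT_i\subset\bG_i$, $i=1,2$, and a $\Qb$-isomorphism $\varphi:\bG_1\rightarrow\bG_2$ such that:
\begin{itemize}
\item[(a)] both tori are maximally split at $\infty$, and $\bT_1$ is maximally split at every $p\in\Sigma$;
\item[(b)] $\varphi$ restricts to an isomorphism $\bT_1\rightarrow\bT_2$ defined over $\Q$;
\item[(c)] the induced map $\fa_{\bT_1}\rightarrow\fa_{\bT_2}$ is an isometry.
\end{itemize}
\end{Prop}

\section{Logarithms of algebraic numbers}
\label{seclog}

This section contains our substitute for Schanuel's conjecture. Call an affine subspace of $\R^N$ special if its direction is spanned by rational vectors. In particular, points are special.

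\begin{Prop}\label{special}
Let $Y\subset\R^N$ be the zero set of a polynomial with real coefficients. Fix $D\geq1$ and $\varepsilon>0$. For $t\geq1$, the set $Y\cap\mathcal L(D,t)^N$ is covered by $O(e^{\varepsilon t})$ special affine subspaces which are contained in $Y$.
\end{Prop}

The proof is an instance of the method of \cite{PW,Pi}, with auxiliary polynomials built by the pigeonhole principle as in \cite{Wi2}. We give the details in order to obtain this precise form.

\subsection{Auxiliary polynomials}
Definable will mean definable in the real field with exponentiation, which is o-minimal \cite{Wi1}. We use the uniform parametrization theorem \cite[Sect.~5]{PW}: given a definable family of subsets of $[0,1]^k$ of dimension less than $k$ and an integer $b\geq1$, every member of the family is the union of the images of $O(1)$ maps defined on $(0,1)^{k-1}$, of class $C^b$ and with $C^b$ norm $O(1)$. The constants depend only on the family and on $b$.

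\begin{Lem}\label{auxiliary}
Fix such a family, $D\geq1$ and $\varepsilon>0$. For every member $Z$ and every $t\geq1$, the points of $Z$ whose coordinates are algebraic, of degree at most $D$ and height at most $t$, lie on $O(e^{\varepsilon t})$ algebraic hypersurfaces of degree $O(1)$. The constants do not depend on $Z$ or $t$.
\end{Lem}

\begin{proof}
By Lemma \ref{northcott}, we may take $t$ large. Set $a=(k+1)D^k$. Choose an integer $M\geq k(a+2)/\varepsilon$, then an integer $d\geq(a+2)M^{k-1}$, and parametrize $Z$ with $b=Md$. Cut $(0,1)^{k-1}$ into $O(e^{\varepsilon t})$ cubes of side at most $e^{-\varepsilon t/k}$. It suffices to find one hypersurface for each parametrizing map $\phi$ and each cube.

There are at least $e^{d^{k+1}t}$ polynomials $R$ in $k$ variables, of degree less than $d$ in each, with integer coefficients in $[0,e^{dt}]$. At the center of the cube, $R\circ\phi$ has at most $b^{k-1}$ Taylor coefficients of order less than $b$, and they are $O(e^{dt})$. By the pigeonhole principle, some difference $R\neq0$ of two of these polynomials has all these Taylor coefficients bounded by
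$$O\big(e^{dt-d^{k+1}t/b^{k-1}}\big)=O\big(e^{dt(1-d/M^{k-1})}\big).$$
On the cube, the remainder in Taylor's formula is $O(e^{dt(1-M\varepsilon/k)})$. Hence $R\circ\phi=O(e^{-(a+1)dt})$ there.

If the coordinates of $z$ have degree at most $D$ and height at most $t$, then $R(z)$ has degree at most $D^k$ and height at most $(k+1)dt+O(1)$. By Liouville's inequality, either $R(z)=0$, or $|R(z)|$ is at least a positive constant times $e^{-adt}$. For large $t$, the polynomial $R$ therefore vanishes at all such points in the image of the cube.
\end{proof}

\subsection{Special subspaces}
Ax's theorem \cite[Corollary 1]{Ax} says that if $f_1,\ldots,f_s$ are power series in several variables, without constant term and linearly independent over $\Q$, then the transcendence degree over $\mathbb C$ of $\mathbb C(f_1,\ldots,f_s,e^{f_1},\ldots,e^{f_s})$ is at least $s$ plus the rank of their Jacobian matrix.

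\begin{proof}[Proof of Proposition \ref{special}]
The set $\mathcal L(D,t)$ is symmetric. After changing the signs of some coordinates, it is enough to cover the points with nonpositive coordinates. We work with their exponentials, which belong to the definable set $Z=\{x\in(0,1]^N\mid\log x\in Y\}$.

Let $\mathcal V\subset\mathbb C^N$ be an irreducible algebraic variety of dimension $k$. The semialgebraic set $\mathcal V\cap\R^N$ has dimension at most $k$. We claim that, if $\mathcal V\cap Z$ has dimension $k$, then $\log(\mathcal V\cap Z)$ lies in a special subspace contained in $Y$.

Indeed, decompose $\mathcal V\cap\R^N$ into finitely many analytic semialgebraic manifolds. Then $Z$ contains a nonempty open subset of a $k$-dimensional one. Thus there is a germ of analytic immersion $u\mapsto x(u)$ from $(\R^k,0)$ into $\mathcal V\cap Z$, and its image is Zariski dense in $\mathcal V$. Set $y=\log x$ and let $W$ be the smallest rational subspace of $\R^N$ containing all the vectors $y(u)-y(0)$. Choose linear forms $\chi_1,\ldots,\chi_s$ with integer coefficients which are coordinates on $W$, and set $f_j=\chi_j(y-y(0))$. These functions are linearly independent over $\Q$ and their Jacobian has rank $k$. The $e^{f_j}$ are constant multiples of Laurent monomials in $x$, so they generate a field of transcendence degree at most $k$. By Ax's theorem, the $f_j$ are algebraically independent. Consequently, the polynomial defining $Y$ vanishes on all of $y(0)+W$. Finally, an integral linear form which vanishes on $W$ defines a monomial which is constant on the germ, hence on $\mathcal V\cap(\mathbb C^\times)^N$. This gives $\log(\mathcal V\cap Z)\subset y(0)+W$, as claimed.

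We now show, by descending induction on $k$, that our points are covered by $O(e^{(N-k)\varepsilon t})$ sets, each of which is either the exponential of a special subspace contained in $Y$, or an irreducible variety of dimension at most $k$ and of degree $O(1)$. For $k=N$, take $\mathbb C^N$.

Let $\mathcal V$ be a variety of dimension $k\geq1$ in the cover. If $\mathcal V\cap Z$ has dimension $k$, we replace $\mathcal V$ using the claim. Otherwise, choose $k$ coordinates which are algebraically independent on $\mathcal V$, and project $\mathcal V\cap Z$ to $[0,1]^k$. The image has dimension less than $k$. As $\mathcal V$ is defined by $O(1)$ equations of degree $O(1)$, this image belongs to a definable family which does not depend on $t$. Lemma \ref{auxiliary} yields $O(e^{\varepsilon t})$ hypersurfaces of degree $O(1)$ in $\mathbb C^N$ which cover our points in $\mathcal V$, and none of which contains $\mathcal V$. By B\'ezout's theorem, each of them cuts $\mathcal V$ in $O(1)$ irreducible varieties of dimension less than $k$ and of degree $O(1)$. This completes the induction.

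For $k=0$, the remaining varieties are points, and we keep only those in $Z$. It remains to replace $\varepsilon$ by $\varepsilon/N$.
\end{proof}

\subsection{Vectors of equal length}
Equip $\R^r$ and $\R^s$ with arbitrary Euclidean norms. A rational isometry will mean a norm preserving linear map $\R^r\rightarrow\R^s$, not necessarily onto, whose matrix has rational entries.

\begin{Cor}\label{equallength}
Fix $D\geq1$ and $\varepsilon>0$. Let $t\geq1$ and let $(x_i,y_i)_{i\in I}$ be a family in $\mathcal L(D,t)^r\times\mathcal L(D,t)^s$ with $\|x_i\|=\|y_i\|$. Assume that, for $i\neq j$, the coordinates of $x_i-x_j$ are linearly independent over $\Q$. Then, for all but $O(e^{\varepsilon t})$ indices $i$, there is a rational isometry $A$ with $y_i=Ax_i$.
\end{Cor}

\begin{proof}
Apply Proposition \ref{special} to $Y=\{(x,y)\mid\|x\|^2=\|y\|^2\}$. After discarding $O(e^{\varepsilon t})$ indices $i$, we may assume that $(x_i,y_i)$ lies in a special subspace $(x_i,y_i)+W\subset Y$ which also contains $(x_j,y_j)$ for some $j\neq i$ in $I$. Expanding the equation of $Y$ along this subspace, we get
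\begin{equation}\label{isotropic}
\|u\|=\|v\|\quad\mbox{and}\quad\langle x_i,u\rangle=\langle y_i,v\rangle\quad\mbox{for }(u,v)\in W.
\end{equation}
The first identity shows that the projection $W\rightarrow\R^r$ is injective. Its image is a rational subspace containing $x_i-x_j$, hence is $\R^r$. Thus $W$ is the graph of a rational isometry $A$. Taking $(u,v)=(x_i,Ax_i)$ in \eqref{isotropic} gives $\langle y_i,Ax_i\rangle=\|x_i\|^2$, and so $\|y_i-Ax_i\|^2=0$.
\end{proof}

\section{Generic elements}
\label{secgeneric}

In order to use Corollary \ref{equallength}, we need exponentially many elements of $\Gamma$ with independent eigenvalues. We obtain them from a quantitative version of the construction of Prasad and Rapinchuk \cite{PR1}. We also arrange that their eigenvalues admit no unexpected roots. This will allow us to recover the root system exactly, and not only up to duality and scaling.

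\subsection{Generic and saturated elements}
\label{defgeneric}
Let $\Gamma$ be a Zariski dense subsemigroup of the arithmetic lattice $\Lambda$. We denote by $\bH_1,\ldots,\bH_J$ the $\Q$-simple factors of $\bG$ and by $\tG$ its simply connected cover. Fix a finite Galois extension $K$ of $\Q$ over which $\bG$ splits and such that $\Lambda^\flat$ is contained in the image of $\tG(K)$. It exists because $\Lambda^\flat$ is finitely generated.

For every maximal $\Q$-torus $\bT$, the group $\mathcal G_K={\rm Gal}(\Qb/K)$ acts on $V(\bT)$ through $W(\bT)$. Let $F(\bT)$ be the fixed field of the kernel of this action. Its degree over $\Q$ is at most $D_0=[K:\Q]\,|W(\bT)|$. For $\gamma$ in $\Lambda^\flat\cap\bT(\Q)$, set
$$P_\gamma=\{\chi\in V(\bT)\mid e_\gamma(\chi)\mbox{ is the class of an element of }F(\bT)^\times\}.$$
This is a $\mathcal G_K$-invariant subgroup. Evaluating weights at a lift of $\gamma$ to $\tG(K)$, we see that
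\begin{equation}\label{weights}P(\bT)\subset P_\gamma.\end{equation}

We say that $\gamma\in\Lambda^\flat$ is generic if it is loxodromic, if its connected centralizer is a maximal torus $\bT_\gamma$, and if $\mathcal G_K$ maps onto $W(\bT_\gamma)$. Since $\gamma$ is loxodromic, $\bT_\gamma$ is then maximally split at $\infty$. We say that a generic element is saturated if $P_\gamma=P(\bT_\gamma)$.

\begin{Lem}\label{modules}
Let $\gamma$ be generic, and write $V(\bT_\gamma)=V_1\oplus\cdots\oplus V_J$ according to the factors $\bH_j$. Every $\mathcal G$-submodule of $V(\bT_\gamma)$ is a sum of some of the $V_j$, every $V_j^c$ is nonzero and $e_\gamma$ is injective. The coordinates of $\lambda(\gamma)$ form a basis of $\Log E(\gamma)^c$ over $\Q$.

In particular, if $\gamma,\gamma'$ are generic and $E(\gamma)\cap E(\gamma')=0$, the $2r$ coordinates of $\lambda(\gamma)$ and $\lambda(\gamma')$ are linearly independent over $\Q$.
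\end{Lem}

\begin{proof}
Under the Weyl group, $V(\bT_\gamma)$ is a sum of pairwise nonisomorphic irreducible representations, one for each absolutely simple factor of $\bG$. The group $\mathcal G$ permutes transitively those contained in a given $V_j$. As its image contains the Weyl group, the first assertion follows.

Since $\bH_j$ is isotropic over $\R$ and $\gamma$ is loxodromic, some root $\alpha\in V_j$ satisfies $|\alpha(\gamma)|\neq1$. Then $\alpha+c\alpha$ is an element of $V_j^c$ outside the kernel of $e_\gamma$. This kernel is a submodule containing no $V_j$, so it is zero. Finally, under the identification of $\fa_{\bT_\gamma}$ with $\fa$, the simple restricted roots form a basis of $V(\bT_\gamma)^c$, and $\Log\circ e_\gamma$ maps it to the coordinates of $\lambda(\gamma)$. The remaining assertions follow from the injectivity of $\Log$ on $\mathbb E^c$.
\end{proof}

\begin{Prop}\label{many}
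Let $\Sigma$ be a finite set of primes. There exists $\delta>0$ such that, for all large $t$, the semigroup $\Gamma$ contains a set $S$ of at least $e^{\delta t}$ generic saturated elements with the following properties. For $\gamma\in S$, one has $\ell(\gamma)\leq t$ and $\bT_\gamma$ is maximally split at every $p\in\Sigma$. For $\gamma\neq\gamma'$ in $S$, one has $E(\gamma)\cap E(\gamma')=0$.
\end{Prop}

\subsection{Local conditions}
We first pass to a convenient subsemigroup. Choose a normal subgroup $\Lambda_0$ of finite index in $\Lambda$ which is the isomorphic image of a torsion free subgroup of $\tG(\Z)$, and identify these two groups. The image of $\Gamma$ in the finite group $\Lambda/\Lambda_0$ is a subgroup. Hence finitely many translates of $\Gamma\cap\Lambda_0$ cover $\Gamma$, and $\Gamma\cap\Lambda_0$ is Zariski dense in $G$. By \cite[Sect.~4.3]{Be1}, it contains a Schottky subsemigroup $\Delta$, which is finitely generated, Zariski dense in $G$, and consists of loxodromic elements.

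The semigroup $\Delta$ is also Zariski dense in $\tG$. Indeed, its Zariski closure is a $\Q$-subgroup, whose real Lie algebra $\mathfrak h$ maps onto the Lie algebra of $G$. By Levi's theorem this map has a section, and the section has trivial components in the compact factors. So $\mathfrak h$ contains the noncompact factors. Being defined over $\Q$, it is the whole Lie algebra.

The closure $\overline\Delta$ of $\Delta$ in the compact group $\prod_p\tG(\Z_p)$ is a closed subsemigroup, hence a subgroup. By strong approximation for Zariski dense subgroups of simply connected semisimple $\Q$-groups \cite{N,We}, it is open. Thus it contains a product $\prod_pU_p$ of open subgroups, with $U_p=\tG(\Z_p)$ for almost all $p$.

\begin{Lem}\label{local}
Let $q_0\geq1$. There is a nonempty open subset $U\subset\overline\Delta$ such that every $\gamma\in\Delta\cap U$ is generic, $\bT_\gamma$ is maximally split at every $p\in\Sigma$, and $P_\gamma/P(\bT_\gamma)$ has no element of prime order at most $q_0$.
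\end{Lem}

\begin{proof}
Let $\bT_p$ be a maximal $\Q_p$-torus of $\tG$ and $O_p$ be a nonempty open subset of $\bT_p(\Q_p)\cap U_p$. The $\tG(\Q_p)$-conjugates of the regular elements of $O_p$ form an open set, since the conjugation map is a submersion at these elements. This open set meets $U_p$. We define $U$ by imposing such a condition at finitely many distinct primes.

For each of them we fix an embedding $\Qb\rightarrow\overline{\Q_p}$. If $p$ splits completely in $K$, the associated decomposition group is contained in $\mathcal G_K$. Note that, as maximal tori are conjugate over an algebraically closed field, the conjugacy classes of the Weyl group and its orbits on the coroots do not depend on the torus.

First, for $p\in\Sigma$, take $\bT_p$ to contain a maximal $\Q_p$-split torus.

Second, for each conjugacy class of the Weyl group, choose a new prime $p$ which splits completely in $K$. The group $\tG$ is split over $\Q_p$, so it has an unramified maximal torus $\bT_p$ on whose characters the Frobenius element acts by an element of this class (see \cite{PR1}). For $\gamma\in\Delta\cap U$, the image of $\mathcal G_K$ in $W(\bT_\gamma)$ then meets every conjugacy class. No proper subgroup of a finite group has this property, so $\gamma$ is generic.

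Third, let $N$ be a common multiple of the orders of the roots of unity of degree at most $D_0$. For each prime $q\leq q_0$ and each orbit of coroots, choose a new prime $p\equiv1\pmod{qN}$ which splits completely in $K$. We take it so large that $U_p$ contains the maximal compact subgroup $\bT_p(\Z_p)$ of a split maximal torus $\bT_p$. Pick a coroot $\alpha^\vee$ of $\bT_p$ in the given orbit and an element $u\in\Z_p^\times$ which is not a $q$-th power, and set
$$O_p=\{\alpha^\vee(u)x^q\mid x\in\bT_p(\Z_p)\}.$$

Let $\gamma\in\Delta\cap U$. Write $P=P(\bT_\gamma)$, $F=F(\bT_\gamma)$ and $R=P\cap qP_\gamma$. As $p$ splits completely in $K$ and $\bT_\gamma$ splits over $\Q_p$, we have $F\subset\Q_p$. Moreover, there is a coroot $\beta^\vee$ of $\bT_\gamma$ in the given orbit such that
$$\chi(\gamma)\in u^{\langle\chi,\beta^\vee\rangle}(\Q_p^\times)^q\quad\mbox{for all }\chi\in P.$$
If $\chi$ is in $R$, then $\chi(\gamma)=\zeta z^q$, where $z\in F^\times$ and $\zeta\in F$ is a root of unity. Since $\zeta^N=1$ and $qN$ divides $p-1$, the number $\zeta$ is a $q$-th power in $\Q_p$. Hence $q$ divides $\langle\chi,\beta^\vee\rangle$. Now $R$ is invariant under $\mathcal G_K$, that is, under the Weyl group, and every orbit of coroots has been used. Thus $q$ divides the pairing of every element of $R$ with every coroot. This means that $R=qP$, so $P_\gamma/P$ has no element of order $q$.
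\end{proof}

\subsection{Counting}
In the next lemma, it matters that the exponent does not depend on the local conditions.

\begin{Lem}\label{count}
There exists $\delta>0$ with the following property. Let $U\subset\overline\Delta$ be a nonempty open set such that $\Delta\cap U$ consists of generic elements. For all large $t$, there are at least $e^{2\delta t}$ elements $\gamma\in\Delta\cap U$ with $\ell(\gamma)\leq t$ whose spaces $E(\gamma)$ have pairwise zero intersections.
\end{Lem}

\begin{proof}
Let $\Ad_j$ be the adjoint representation on the Lie algebra of $\bH_j$ and $\mathcal A_j$ be the $\Q$-algebra spanned by $\Ad_j\tG(\Q)$. It is semisimple, so the form $(x,y)\mapsto\tr(xy)$ is nondegenerate on it. Set $d_j=\dim\mathcal A_j$ and $d=\max_jd_j$.

The pairs formed by the attractive and repelling flags of the elements of $\Delta$ are Zariski dense in the space of pairs of flags \cite[Sect.~3.6]{Be1}. So we can find two elements of $\Delta$ whose four flags are pairwise in general position. By the ping-pong argument in the real flag variety of each $\bH_j$, large powers $a$ and $b$ of these elements generate a free semigroup on which every $\Ad_j$ is injective. Fix $o\in X$ and let $\kappa$ be the larger of the distances from $o$ to $ao$ and to $bo$. We will show that $\delta=(\log2)/(5\kappa d)$ is suitable.

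We may assume that $U$ is a coset of an open normal subgroup $U'$ of $\overline\Delta$. Choose a finite set $\Phi\subset\Delta$ meeting every coset of $U'$. As $\Delta\subset(\Delta\cap U')\Phi^{-1}$, the semigroup $\Delta\cap U'$ is Zariski dense. By avoiding finitely many proper subvarieties at each step, we can choose $s_1,\ldots,s_{Jd}$ in $\Delta\cap U'$ such that, for every $j$, any $d_j$ of the elements $\Ad_js_i$ form a basis of $\mathcal A_j$.

Let $\Delta_t$ be the set of $\gamma\in\Delta\cap U$ with $\ell(\gamma)\leq t$. Let $S\subset\Delta_t$ be a maximal subset whose spaces $E(\gamma)$ have pairwise zero intersections. It is finite by Lemmas \ref{northcott} and \ref{heights}. For $\gamma\in\Delta_t$, there is $\gamma'\in S$ with $E(\gamma)\cap E(\gamma')\neq0$. By Lemma \ref{modules}, this intersection contains $e_\gamma(V_j)$ for some $j$. In other words, the classes of all eigenvalues of $\Ad_j\gamma$ lie in $E(\gamma')$. By Lemmas \ref{northcott} and \ref{heights} again, there is a set $\mathcal T\subset\Q$, with $|\mathcal T|\leq|S|\,t^{O(1)}$ for large $t$, such that every $\gamma\in\Delta_t$ satisfies $\tr\Ad_j\gamma\in\mathcal T$ for some $j$.

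Let $w$ be one of the $2^k$ words of length $k=\lfloor t/(2\kappa)\rfloor$ in $a$ and $b$, and choose $f\in\Phi$ with $wf\in U$. The $Jd$ elements $wfs_i$ move $o$ by at most $\kappa k+O(1)$, so they belong to $\Delta_t$ for large $t$. Hence, for some $j$, there are $d$ indices $i$ such that
$$\tr\big(\Ad_j(wf)\Ad_j(s_i)\big)\in\mathcal T.$$
The data of $f$, of $j$, of these indices and of these traces determine $\Ad_jw$, and therefore $w$. We obtain $2^k=O(|\mathcal T|^d)$, which gives $|S|\geq e^{2\delta t}$ for large $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{many}]
Let $\delta$ be given by Lemma \ref{count}, and let $n$ be the absolute rank of $\bG$. For an integer $q_0$ to be chosen, let $U$ be given by Lemma \ref{local}, and let $S$ be a set of at least $e^{2\delta t}$ elements as in Lemma \ref{count}. We only have to discard the elements of $S$ which are not saturated.

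If $\gamma\in S$ is not saturated, then $P_\gamma$ contains a lattice in which $P(\bT_\gamma)$ has prime index $q>q_0$. By Minkowski's theorem, there is $\chi\neq0$ in $P_\gamma$ whose coordinates in a basis of fundamental weights are at most $q_0^{-1/n}$ in absolute value. By Lemmas \ref{heights} and \ref{modules}, the element $e_\gamma(\chi)\in E(\gamma)$ is nonzero and has height at most $C'q_0^{-1/n}t$, where $C'$ does not depend on $q_0$. It is the class of a number of degree at most $D_0$, and distinct elements of $S$ give distinct classes. Choose $q_0$ so that $D_0(D_0+1)C'q_0^{-1/n}\leq\delta$. By Lemma \ref{northcott}, only $O(e^{\delta t})$ elements of $S$ are not saturated.
\end{proof}

\section{Lengths and maximal tori}
\label{seclengths}

We now combine Sections \ref{seclog} and \ref{secgeneric} to prove Proposition \ref{commontorus}.

\subsection{From lengths to Jordan projections}
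We keep the notation of Section \ref{secgeneric}.

\begin{Lem}\label{match}
Equip $\R^s$ with a Euclidean norm and let $\Omega\subset\R^s$. Assume that there are $C,D\geq1$ such that, for $t\geq1$, every $y\in\Omega$ with $\|y\|\leq t$ belongs to $\mathcal L(D,Ct)^s$. Assume also that $L(\Gamma)\setminus\{\|y\|\mid y\in\Omega\}$ is negligible.

Then, for every finite set of primes $\Sigma$, there exist a generic saturated element $\gamma\in\Gamma$, whose torus is maximally split at every $p\in\Sigma$, and a rational isometry $A:\fa\rightarrow\R^s$ such that $A\lambda(\gamma)\in\Omega$.
\end{Lem}

\begin{proof}
Take $\delta$ and $S$ as in Proposition \ref{many}, with $t$ large. By Lemmas \ref{heights} and \ref{modules}, the vectors $\lambda(\gamma)$, $\gamma\in S$, may be used as the vectors $x_i$ in Corollary \ref{equallength}, with a height bound proportional to $t$.

Consider first the elements $\gamma\in S$ which have the same length as another element of $S$, and choose one such element $\gamma'$ for each. By Lemma \ref{modules}, $\lambda(\gamma')$ is not the image of $\lambda(\gamma)$ under a rational matrix. By Corollary \ref{equallength}, there are only $O(e^{\delta t/2})$ such elements $\gamma$.

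The other elements of $S$ have distinct lengths. Hence, for all but $O(e^{\delta t/2})$ of them, there is $y_\gamma\in\Omega$ with $\|y_\gamma\|=\|\lambda(\gamma)\|$. We apply Corollary \ref{equallength} to the pairs $(\lambda(\gamma),y_\gamma)$, which leaves $O(e^{\delta t/2})$ further exceptions. Since $|S|\geq e^{\delta t}$, some element remains.
\end{proof}

\subsection{From Jordan projections to root systems}
The first part of the following proof is modelled on the isogeny theorem of \cite[Sect.~4]{PR2}. Saturation then turns the isogeny into an isomorphism.

\begin{proof}[Proof of Proposition \ref{commontorus}]
Fix a field $K$ as in Subsection \ref{defgeneric} which is suitable for both lattices. By Lemma \ref{heights}, we may apply Lemma \ref{match} to $\Gamma_1$, with $\Omega$ the set of Jordan projections of the axial elements of $\Lambda_2$. We obtain a generic saturated element $\gamma_1\in\Gamma_1$, an axial element $\gamma_2\in\Lambda_2$ and a rational isometry $A:\fa_1\rightarrow\fa_2$ with
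\begin{equation}\label{jordan}A\lambda(\gamma_1)=\lambda(\gamma_2).\end{equation}
The torus $\bT_1=\bT_{\gamma_1}$ is maximally split at $\infty$ and at every $p\in\Sigma$. With $m$ as in Subsection \ref{eigenvalues}, let $\bT_2$ be a maximal $\Q$-torus of $\bG_2$ containing the semisimple element $\gamma_2^m\in\Lambda_2^\flat$. The hypothesis of Theorem \ref{main} is symmetric, so each step below may also be carried out with the indices exchanged.

\emph{Step 1: the ranks.} As $A$ has a rational left inverse, the coordinates of $\lambda(\gamma_1)$ are rational combinations of those of $\lambda(\gamma_2)$. By Lemmas \ref{heights} and \ref{modules} and the injectivity of $\Log$ on $\mathbb E^c$, we get $E(\gamma_1)^c\subset E(\gamma_2^m)$. By Lemma \ref{modules}, no proper submodule of $E(\gamma_1)$ contains $E(\gamma_1)^c$. Hence $E(\gamma_1)\subset E(\gamma_2^m)$ and
$$\dim\bT_1=\dim E(\gamma_1)\leq\dim E(\gamma_2^m)\leq\dim\bT_2.$$
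We also have $\dim\fa_1\leq\dim\fa_2$. By symmetry, all these inequalities are equalities. In particular, $E(\gamma_1)=E(\gamma_2^m)$ and $e_{\gamma_2^m}$ is injective, so that $\gamma_2^m$ generates a Zariski dense subgroup of $\bT_2$.

\emph{Step 2: the element $\gamma_2$ belongs to $\bT_2(\Q)$.} The automorphism of the complexified Lie algebra of $G_2$ defined by $\gamma_2$ commutes with $\gamma_2^m$, hence with $\bT_2$. Thus it fixes a Cartan subalgebra pointwise, and so it is inner. This means that $\gamma_2$ is in $G_2$, hence in $\Lambda_2^\flat\subset\bG_2(\Q)$. There it still commutes with $\gamma_2^m$, so it centralizes $\bT_2$ and belongs to $\bT_2(\Q)$.

\emph{Step 3: an isogeny.} We now have an isomorphism of $\mathcal G$-modules $e_{\gamma_1}^{-1}\circ e_{\gamma_2}:V(\bT_2)\rightarrow V(\bT_1)$. Let
$$B:V(\bT_1)^*\rightarrow V(\bT_2)^*$$
be its transpose. The group $\mathcal G_K$ maps onto $W(\bT_1)$ and into $W(\bT_2)$, so $BW(\bT_1)B^{-1}\subset W(\bT_2)$. By symmetry the two Weyl groups have the same order, and
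\begin{equation}\label{weyl}BW(\bT_1)B^{-1}=W(\bT_2).\end{equation}

As the two modules are isomorphic, we have $F(\bT_1)=F(\bT_2)$. By \eqref{weights}, the map $e_{\gamma_1}^{-1}\circ e_{\gamma_2}$ therefore sends $P(\bT_2)$ into $P_{\gamma_1}$, which is $P(\bT_1)$ because $\gamma_1$ is saturated. By duality,
\begin{equation}\label{lattice}BQ^\vee(\bT_1)\subset Q^\vee(\bT_2).\end{equation}

Since $B$ commutes with $c$, it maps $\fa_{\bT_1}$ onto $\fa_{\bT_2}$. The real ranks being equal, $\bT_2$ is maximally split at $\infty$. By construction, $B$ sends $\Log\circ e_{\gamma_1}$ to $\Log\circ e_{\gamma_2}$. After identifying $\fa_{\bT_i}$ with $\fa_i$, it becomes a rational map sending $\lambda(\gamma_1)$ to $\lambda(\gamma_2)$. The coordinates of $\lambda(\gamma_1)$ are linearly independent over $\Q$, so \eqref{jordan} shows that this map is $A$. Hence
\begin{equation}\label{isometry}B:\fa_{\bT_1}\rightarrow\fa_{\bT_2}\mbox{ is an isometry.}\end{equation}

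\emph{Step 4: equality in \eqref{lattice}.} Exchanging the indices gives a map $B'$ in the other direction, for another pair of tori which are maximally split at $\infty$. Any two such tori of $\bG_i$ are conjugate under $\bG_i(\R)$. Thus we may regard $B'$ as a map $V(\bT_2)^*\rightarrow V(\bT_1)^*$ which commutes with $c$ and satisfies the analogues of \eqref{weyl}, \eqref{lattice} and \eqref{isometry}.

The lines spanned by the coroots are the $(-1)$-eigenspaces of the reflections in the Weyl group. By \eqref{weyl}, $B$ and $B'$ map coroot lines onto coroot lines, and irreducible components onto irreducible components. The restriction of $B'B$ to $\fa_{\bT_1}$ is an isometry which maps the lattice $\fa_{\bT_1}\cap Q^\vee(\bT_1)$ into itself, so it has finite order. Hence some power $(B'B)^k$, $k\geq1$, is the identity on $\fa_{\bT_1}$ and preserves each coroot line. As the sum of two adjacent simple coroots is a coroot, this power is scalar on each irreducible component.

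Let $V_i'\subset V(\bT_i)^*$ be the sum of the components onto which $\fa_{\bT_i}$ has nonzero projection. These are the components which come from the isotropic $\R$-simple factors. We have $BV_1'=V_2'$ and $B'V_2'=V_1'$, and $(B'B)^k$ is the identity on $V_1'$. In bases of the lattices $Q^\vee(\bT_i)\cap V_i'$, the restrictions of $B$ and $B'$ have integral matrices, and their determinants must then be $\pm1$. So \eqref{lattice} is an equality on every component contained in $V_1'$. Every component is a Galois conjugate of one of these, because no $\Q$-simple factor of $\bG_1$ is anisotropic over $\R$. As $B$ is $\mathcal G$-equivariant, we conclude that $BQ^\vee(\bT_1)=Q^\vee(\bT_2)$.

The coroots are the primitive vectors of the coroot lattice on the coroot lines. Therefore $B$ is an isomorphism between the two systems of coroots. By the isomorphism theorem for adjoint groups, it is induced by a $\Qb$-isomorphism $\varphi:\bG_1\rightarrow\bG_2$ with $\varphi(\bT_1)=\bT_2$. The restriction of $\varphi$ to $\bT_1$ is defined over $\Q$ because $B$ is $\mathcal G$-equivariant, and (c) is \eqref{isometry}.
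\end{proof}

\section{Inner forms with a common torus}
\label{secinner}

It remains to recover the group from a well chosen torus. The arguments of this section are those of Prasad and Rapinchuk \cite{PR2,PR3} and Garibaldi \cite{Ga}, arranged so as to treat all types at once.

\subsection{Local triviality}
Let $\varphi:\bG_1\rightarrow\bG_2$ be an inner twisting. This means that $\varphi$ is a $\Qb$-isomorphism such that the cocycle $\sigma\mapsto\varphi^{-1}\circ{}^\sigma\varphi$ takes values in the group of inner automorphisms, which is $\bG_1(\Qb)$. Let $\xi\in H^1(\Q,\bG_1)$ be its class. We say that $\varphi$ preserves the index at a place $v$ if it maps a minimal parabolic $\Q_v$-subgroup of $\bG_1$ to a $\bG_2(\overline{\Q_v})$-conjugate of a minimal parabolic $\Q_v$-subgroup of $\bG_2$.

\begin{Lem}\label{trivial}
Assume that $\varphi$ preserves the index at $v$. If $v=\infty$, or if the semisimple anisotropic kernel of $\bG_1$ over $\Q_v$ has no factor of type other than $A_1$, then $\xi$ is trivial in $H^1(\Q_v,\bG_1)$.
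\end{Lem}

\begin{proof}
Let ${\bf P}_i\subset\bG_i$ be a minimal parabolic $\Q_v$-subgroup and $\bM_i\subset{\bf P}_i$ be a Levi $\Q_v$-subgroup. After composing $\varphi$ with an inner automorphism over $\overline{\Q_v}$, we may assume that it maps $({\bf P}_1,\bM_1)$ to $({\bf P}_2,\bM_2)$. The cocycle then takes values in the stabilizer of the first pair, which is $\bM_1$.

As $\bG_1$ is adjoint, the center of $\bM_1$ is a torus whose character group has a basis permuted by the Galois group, given by the simple roots outside $\bM_1$. The first cohomology of this center vanishes by Hilbert's Theorem 90. So it suffices to show that the image of the cocycle in the adjoint group $\bM_1^{\rm ad}$ is trivial in cohomology. Now $\bM_1^{\rm ad}$ and its twist $\bM_2^{\rm ad}$ by this cocycle are both anisotropic over $\Q_v$.

If $v=\infty$, every class is represented by an element $x$ of the compact group $\bM_1^{\rm ad}(\R)$ with $x^2=e$ \cite[Chap.~III, Sect.~4.5]{Se}, and conjugation by $x$ is a Cartan involution of the twisted group. The latter is compact only if $x=e$.

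If $v$ is finite, Kneser's theorem \cite[Theorem 6.5]{PlR} and the assumption show that $\bM_1^{\rm ad}$ is a possibly empty product of groups ${\rm Res}_{F/\Q_v}{\rm PGL}_1(\mathcal D)$, where $\mathcal D$ is a quaternion division algebra over a finite extension $F$ of $\Q_v$. The first cohomology set of such a factor classifies the quaternion algebras over $F$. There are two of them, and the nontrivial class gives the matrix algebra, whose group is isotropic. So the class is trivial again.
\end{proof}

\subsection{Conclusion}
We use two classical Hasse principles. For an adjoint semisimple $\Q$-group $\bG$, the map $H^1(\Q,\bG)\rightarrow\prod_vH^1(\Q_v,\bG)$ is injective \cite[Theorem 6.22]{PlR}. A variety of parabolic subgroups of $\bG$ which has a point over every $\Q_v$ has a rational point \cite[Satz 4.3.3]{Ha}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma$ be the finite set of primes at which $\bG_1$ or $\bG_2$ is not quasi-split, and let $\bT_1$, $\bT_2$ and $\varphi$ be as in Proposition \ref{commontorus}. For $\sigma\in\mathcal G$, the automorphism $\varphi^{-1}\circ{}^\sigma\varphi$ fixes $\bT_1$ pointwise, so it is inner. Thus $\varphi$ is an inner twisting. Let $\xi$ be its class.

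For $p\in\Sigma$, the proposition shows that the $\Q_p$-rank of $\bG_1$ is at most that of $\bG_2$. By symmetry, they are equal. Hence both tori are maximally split at every $v\in\Sigma\cup\{\infty\}$. A generic cocharacter of the largest $\Q_v$-split subtorus of $\bT_1$ and its image under $\varphi$ then define minimal parabolic $\Q_v$-subgroups which correspond under $\varphi$. At the other places, both groups are quasi-split. So $\varphi$ preserves the index at every place. By the second Hasse principle, the Tits indices over $\Q$ are also the same.

We claim that any $\R$-isomorphism $\psi:\bG_1\rightarrow\bG_2$ of the form $\varphi\circ\Int(g)$, with $g\in\bG_1(\mathbb C)$, induces an isometry $X_1\rightarrow X_2$. Indeed, the metric of $X_i$ is defined by an invariant bilinear form $b_i$ on the Lie algebra of $\bG_i(\R)$, which is a linear combination of the Killing forms of the noncompact simple ideals. The form $\psi^*b_2$ is again such a combination, so it is determined by its restriction to $\fa_{\bT_1}$. After complexification it is equal to $\varphi^*b_2$, by invariance. Proposition \ref{commontorus}(c) now gives $\psi^*b_2=b_1$, which proves the claim. By Lemma \ref{trivial}, the class $\xi$ is trivial over $\R$, so such a $\psi$ exists. This proves (i).

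As the local indices agree, $\Sigma$ is the set of primes at which $\bG_1$ is not quasi-split, and it depends only on $\bG_1$. By Lemma \ref{trivial}, the class $\xi$ is trivial at every place outside $\Sigma$. The sets $H^1(\Q_p,\bG_1)$ are finite \cite[Chap.~III, Sect.~4]{Se}, so the first Hasse principle leaves finitely many possibilities for $\xi$. This class determines $\bG_2$, and the relation $\varphi^*b_2=b_1$ determines the metric. This proves (ii).

Assume finally that the anisotropic kernels of $\bG_1$ over the fields $\Q_p$ have only factors of type $A_1$. By the tables of \cite{Ti}, this is automatic for the types $A_1$, $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$ and $G_2$. By Lemma \ref{trivial}, the class $\xi$ is trivial at every place, hence trivial. Thus $\varphi\circ\Int(g)$ is defined over $\Q$ for some $g\in\bG_1(\Qb)$. This isomorphism maps $\bG_1(\Z)$ to a group commensurable with $\bG_2(\Z)$ and, by the claim, it induces an isometry. This proves (iii).
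\end{proof}

\begin{proof}[Proof of Corollary \ref{isospectral}]
Write $M_i=\Lambda_i\backslash X_i$. Isospectral compact locally symmetric manifolds of nonpositive curvature have the same set of lengths of closed geodesics. This is \cite[Theorem 10.1]{PR2}, which rests on the trace formula and on \cite{DKV}, and does not involve Schanuel's conjecture. So $L(\Lambda_1)=L(\Lambda_2)$. If both lattices are arithmetic, Theorem \ref{main} applies with $\Gamma_i=\Lambda_i$, by the Borel density theorem.

Assume now that both manifolds are irreducible and that $M_1$ has rank at least two. By Margulis' arithmeticity theorem \cite[Chap.~IX]{Ma}, $\Lambda_1$ is arithmetic, and it suffices to show that $M_2$ does not have rank one.

Suppose it does. By Weyl's law, $\dim M_2=\dim M_1\geq4$. By local rigidity, the adjoint image of a finite index subgroup of $\Lambda_2$ has entries in a number field, in a suitable basis \cite[Chap.~VI and VII]{Ra}. There are an integer $m\geq1$ and a constant $\kappa>0$ such that, for every axial $\gamma\in\Lambda_2$, the element $\gamma^m$ is in this subgroup and $\Ad\gamma^m$ has spectral radius $e^{\kappa\ell(\gamma)}$. As $M_2$ is compact, $\gamma^m$ is conjugate to a word of length $O(1+\ell(\gamma))$ in a fixed finite set of generators of the subgroup. Hence $e^{\kappa\ell(\gamma)}$ is algebraic, of bounded degree and of height $O(1+\ell(\gamma))$. We may thus apply Lemma \ref{match} to $\Lambda_1$ and to $\Omega=\kappa L(\Lambda_2)\subset\R$, with the norm $|y|/\kappa$. It yields an injective linear map $\fa_1\rightarrow\R$, which contradicts $\dim\fa_1\geq2$.
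\end{proof}

\end{document}
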